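\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb,esint}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newtheorem{tw}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Steady Navier--Stokes--Fourier flow past an obstacle\\ at arbitrary Reynolds and Mach numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence of a steady flow of a viscous, compressible and heat conducting fluid past a bounded three-dimensional body. The velocity, density and temperature at infinity are arbitrary, so supersonic streams are allowed. The pressure must grow fast enough at large densities, and the heat conductivity at large temperatures. The required exponents depend only on the shape of the body and on the ratio of the viscosities. The solution is weak, and its drag is bounded by a power of the speed. The result is new also for barotropic fluids. The main tool is an energy estimate weighted by a power of a regularized Bernoulli function.
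\end{abstract}

\noindent\textbf{Keywords.} Steady Navier--Stokes--Fourier system; exterior domain; large data; supersonic flow; Bernoulli function.

\section{Introduction}
We study the steady motion of a compressible heat conducting fluid around a body held fixed in a uniform stream. The body $\mathcal B\subset\R^3$ is the closure of a nonempty bounded open set with Lipschitz boundary $\Gamma$. The fluid fills $\Omega=\R^3\setminus\mathcal B$, which we assume connected. Its density $\rho$, velocity $v$ and temperature $\theta$ obey the Navier--Stokes--Fourier (NSF) system
\begin{equation}\label{main}
\begin{array}{ll}
\dv(\rho v)=0&\mbox{in }\Omega,\\
\dv(\rho v\otimes v)-\dv\bS(\nabla v)+\nabla\pi(\rho,\theta)=0&\mbox{in }\Omega,\\
c_v\dv(\rho\theta v)-\dv(\kappa(\theta)\nabla\theta)=\bS(\nabla v):\nabla v-R\rho\theta\dv v\quad&\mbox{in }\Omega,\\
v=0,\quad \kappa(\theta)\,\partial\theta/\partial\mathbf n=0&\mbox{on }\Gamma,\\
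(\rho,v,\theta)\to(\bar\rho,\bar v,\bar\theta)&\mbox{as }|x|\to\infty.
\end{array}
\end{equation}
The stress and the pressure are
\begin{equation}\label{const}
\bS(\nabla v)=\mu\Big(\nabla v+\nabla^Tv-\frac23\dv v\,\mathbf I\Big)+\lambda\dv v\,\mathbf I,
\qquad \pi(\rho,\theta)=\pi_c(\rho)+R\rho\theta,
\end{equation}
with constants $\mu,c_v>0$ and $\lambda,R\ge0$. The internal energy is $e_c(\rho)+c_v\theta$, where $e_c'=\pi_c/\rho^2$. Equation \eqref{main}$_3$ is its balance, with $e_c$ eliminated by means of \eqref{main}$_1$. For $R=0$ the first two equations decouple and form the barotropic Navier--Stokes system.

The function $\pi_c$ is continuous on an interval $[0,\rho_*)$, $0<\rho_*\le\infty$, and of class $C^1$ in its interior. We assume that for some $\gamma>3$
\begin{equation}\label{pc}
\pi_c(0)=0,\qquad \pi_c'>0,\qquad \lim_{\rho\to\rho_*}\pi_c(\rho)=\infty,\qquad
\liminf_{\rho\to\rho_*}\frac{\rho\,\pi_c'(\rho)}{\pi_c(\rho)}>\gamma .
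\end{equation}
This includes power laws ($\rho_*=\infty$) and hard sphere laws ($\rho_*<\infty$). The conductivity is continuous on $[0,\infty)$, and for some $m\ge2$ and $\kappa_1,\kappa_2>0$
\begin{equation}\label{kappa}
\kappa_1(1+\theta^m)\le\kappa(\theta)\le\kappa_2(1+\theta^m).
\end{equation}

{\bf Known results.}
For an incompressible fluid, Leray \cite{Le} constructed a steady flow past a three-dimensional body for every $\bar v$; see \cite{Ga} for the later theory. For a compressible fluid, strong solutions were obtained for small $\bar v$ by Matsumura and Nishida \cite{MN}, Padula \cite{Pa}, and Novotn\'y and Padula \cite{NoPa}.

The theory of steady weak solutions with large data goes back to Lions \cite{Li}; see also \cite{NoS,PW}. It was carried over to the NSF system by Mucha and Pokorn\'y \cite{MuPo}, with constitutive laws of the type \eqref{const}--\eqref{kappa}, and developed further in \cite{NoPo,GuPo}. These results are for impermeable boundaries. As far as we know, those on exterior domains (see \cite{Li,NoS}) concern a fluid at rest at infinity.

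Less is known when a stream passes through the domain. Piasecki and Pokorn\'y \cite{PiPo} found strong solutions of the NSF system in a finite channel near a uniform stream, and stressed the importance of flows with large velocity. In their theorem the stream is not small, but its disturbance is. Feireisl and Novotn\'y \cite{FN} allowed large inflow and outflow in a bounded domain for a barotropic fluid with hard sphere pressure; see also the recent paper \cite{MNPTW}. There the density is bounded in advance, so that the Leray--Hopf extension of the data applies as in the incompressible case.

We know of no existence result for \eqref{main}, or for its barotropic version, with $\bar v$ arbitrary.

{\bf Uniform stream and weak solutions.}
As in \cite{PiPo}, the reference state is a uniform stream $(\bar\rho,\bar v,\bar\theta)$, where $0<\bar\rho<\rho_*$ and $\bar\theta>0$. Here the body brings the fluid to rest, so the disturbance is as large as the stream itself. Fix $\chi\in C_c^\infty(\R^3)$ equal to $1$ near $\mathcal B$. The force which the fluid exerts on the body is
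\begin{equation}\label{drag}
D=\int_\Omega\big(\rho v\otimes v+\pi\mathbf I-\bS(\nabla v)\big)\nabla\chi\,dx .
\end{equation}
By \eqref{main}$_2$ it does not depend on $\chi$.

We call $(\rho,v,\theta)$ a \emph{weak solution} to \eqref{main} if the following three conditions hold.

\noindent{\bf 1.} We have $0\le\rho<\rho_*$ and $\theta>0$ a.e., $v|_\Gamma=0$, and
\begin{equation}\label{class}
\begin{gathered}
\rho-\bar\rho,\ v-\bar v,\ \theta-\bar\theta\in L_6(\Omega),\qquad
\nabla v,\ \nabla\log\theta,\ \nabla\theta^{m/2}\in L_2(\Omega),\\
\pi(\rho,\bar\theta)-\pi(\bar\rho,\bar\theta)\in L_2(\Omega)+L_6(\Omega).
\end{gathered}
\end{equation}
{\bf 2.} For all $\phi\in C_c^\infty(\R^3)$ and $\varphi\in C_c^\infty(\Omega;\R^3)$,
\begin{gather}
\int_\Omega\rho v\cdot\nabla\phi=0,\label{w1}\\
\int_\Omega\big(\rho v\otimes v+\pi\mathbf I-\bS(\nabla v)\big):\nabla\varphi=0,\label{w2}\\
\int_\Omega\big(\kappa(\theta)\nabla\theta-c_v\rho\theta v\big)\cdot\nabla\phi
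=\int_\Omega\big(\bS(\nabla v):\nabla v-R\rho\theta\dv v\big)\phi .\label{w3}
\end{gather}
{\bf 3.} The entropy production is controlled by the power of the drag:
\begin{equation}\label{w4}
\bar\theta\int_\Omega\Big(\frac{\bS(\nabla v):\nabla v}{\theta}+\kappa(\theta)|\nabla\log\theta|^2\Big)\le\bar v\cdot D .
\end{equation}

Our main result is a compressible counterpart of Leray's theorem.

\begin{tw}\label{t1}
There is a number $m_0\ge2$, depending only on the shape of $\mathcal B$ and on $\lambda/\mu$, with the following property. Assume \eqref{const}--\eqref{kappa} with $m\ge m_0$ and $\gamma\ge2m_0+3$. Then for all $\bar v\in\R^3$, $\bar\rho\in(0,\rho_*)$ and $\bar\theta>0$ system \eqref{main} has a weak solution. It satisfies
\begin{equation}\label{poly}
|D|+\|\nabla v\|_{L_2(\Omega)}^2\le C(1+|\bar v|)^{m_0+1},
\end{equation}
where $C$ does not depend on $\bar v$.
\end{tw}

Taking $R=0$ and any admissible $\kappa$ we obtain the same statement for the barotropic system, in particular for the pressure $\rho^{\gamma'}$ with any $\gamma'>2m_0+3$.

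The number $m_0$ is independent of the size of the body and of the Reynolds and Mach numbers. The growth conditions concern only the limits $\rho\to\rho_*$ and $\theta\to\infty$. On a given compact range of states the fluid may therefore be as close as we wish to an ideal gas with constant conductivity. On the other hand, we do not compute $m_0$, and the value given by the proof is large. The pure ideal gas law and the pure law $\rho^{7/5}$ are not covered, and we claim neither uniqueness nor further regularity.

If the power is prescribed instead of the speed, explicit exponents suffice.

\begin{tw}\label{t2}
Assume \eqref{const}--\eqref{kappa} with $\gamma>3$ and $m\ge2$. Let $\bar\rho\in(0,\rho_*)$, $\bar\theta>0$, $P>0$, and let $e$ be a unit vector. Then for some positive multiple $\bar v$ of $e$ system \eqref{main} has a weak solution with $\bar v\cdot D=P$.
\end{tw}

{\bf Notation.}
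Replacing $\rho$ by $\rho/\mu$ and $\theta$ by $\theta/\bar\theta$, and dividing the equations by $\mu$, we may and do assume
$$\mu=1,\qquad\bar\theta=1.$$
This preserves \eqref{const}--\eqref{kappa}, the exponents $\gamma,m$ and the ratio $\lambda/\mu$. We put $\nu=\lambda+\frac43$. Velocities and densities are extended by zero to $\mathcal B$, and $E=\|\nabla v\|_{L_2}$. Lebesgue and Sobolev spaces are denoted by $L_s$ and $W^1_s$. The index ``loc'' refers to bounded sets, which may touch $\Gamma$. We write $f_U=\fint_Uf$ for a mean value, $B(x,s)$ for an open ball, and $d(x)=\operatorname{dist}(x,\Gamma)$.

We use two kinds of generic constants. A constant $C_0$ depends only on $\lambda$ and on the geometric constant $A$ introduced below. A constant $C$ may also depend on $\mathcal B$, $\chi$, $\bar\rho$ and the constitutive laws. Except in Section \ref{s4}, it does not depend on $\bar v$ or on the parameters $P$ and $n$ of the approximation.

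\section{Preliminaries}
\subsection{Auxiliary results}
Since $\Gamma$ is compact and Lipschitz and $\Omega$ is connected, there is $A\ge1$ with the following two standard properties.
\begin{itemize}
\item[(G1)] Any $x,y\in\Omega$ are joined by a curve $z:[0,L]\to\Omega$, parametrized by arc length, with $L\le A|x-y|$ and $d(z(t))\ge\min\{t,L-t\}/A$.
\item[(G2)] $|\{y\in B(x,s):d(y)<ts\}|\le Ats^3$ for all $x\in\R^3$, $s>0$ and $0<t\le1$.
\end{itemize}
The first says that $\Omega$ is a uniform domain, cf.\ \cite{Jo}. The second holds because $\Gamma\cap B(x,2s)$ is covered by $O(t^{-2})$ balls of radius $ts$. Dilations of $\mathcal B$ do not change $A$.

We use the Sobolev inequality $\|f\|_{L_6}\le C\|\nabla f\|_{L_2}$ in $\Omega$ for functions with bounded support. We also use it in $\R^3$, with an absolute constant, for functions vanishing outside a set of finite measure. For $\nabla v\in L_2(\R^3)$ and $\varphi\in W^1_2(\R^3)$, integration by parts gives
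\begin{equation}\label{korn}
\int\bS(\nabla v):\nabla\varphi=\int\nabla v:\nabla\varphi+\Big(\lambda+\frac13\Big)\int\dv v\dv\varphi
=\int\operatorname{curl}v\cdot\operatorname{curl}\varphi+\nu\int\dv v\dv\varphi .
\end{equation}

For large $n$ let $\Omega_n=\Omega\cap B(0,n)$. Let $V$ be the space of vector fields in $W^1_2(\Omega_n)$ vanishing on $\partial\Omega_n$. Let $H$ be the space of functions in $W^1_2(\Omega_n)$ vanishing on the sphere $|x|=n$.

\begin{lem}\label{necas}
For $f\in L_2(\Omega_n)$ we have, with $C$ independent of $n$,
$$
\|f-f_{\Omega_n}\|_{L_2+L_6}\le C\sup\Big\{\int_{\Omega_n}f\dv\varphi:\ \varphi\in V,\ \|\varphi\|_{W^1_2}+\|\nabla\varphi\|_{L_{6/5}}\le1\Big\}.
$$
\end{lem}
\begin{proof}
The sets $\Omega_n$ are John domains with a common constant. On a bounded John domain the divergence has a linear right inverse, from functions with zero mean to fields with zero trace, such that $\|\nabla\varphi\|_{L_s}\le C\|\dv\varphi\|_{L_s}$ for each $1<s<\infty$. The constant depends only on $s$ and on the John constant \cite{DRS}. Apply this operator to $g-g_{\Omega_n}$, where $g$ lies in the unit ball of $L_2\cap L_{6/5}$, the dual of $L_2+L_6$. It remains to note that $\|\varphi\|_{L_2}\le C\|\nabla\varphi\|_{L_{6/5}}$.
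\end{proof}

Next we introduce a variant of Calder\'on's maximal function \cite{Ca}. For a vector valued $f\in W^1_{2,\loc}(\R^3)$ and an open ball $B$ of radius $\ell$ put
\begin{gather*}
\omega_f(B)=\frac1\ell\inf_c\Big(\fint_B|f-c|^3\Big)^{1/3},\qquad f^\sharp(x)=\sup_{B\ni x}\omega_f(B),\\
G_f(x)=f^\sharp(x)+\int_{d(x)}^\infty\omega_f(B(x,s))\,\frac{ds}s .
\end{gather*}
The function $f^\sharp$ is lower semicontinuous, and mollification shows that $|\nabla f|\le C_0f^\sharp$ a.e. If $B\subset B'$ have radii $\ell$ and $\ell'$, then $\omega_f(B)\le(\ell'/\ell)^2\omega_f(B')$. Summing over the balls $B(x,2^{-i}s)$, we obtain at every Lebesgue point $x$ of $f$
\begin{equation}\label{tele}
\Big(\fint_{B(x,s)}|f-f(x)|^3\Big)^{1/3}\le C_0\int_0^{2s}\omega_f(B(x,t))\,dt .
\end{equation}

\begin{lem}\label{max}
{\rm(i)} $\|G_f\|_{L_2(\R^3)}\le C_0\|\nabla f\|_{L_2(\R^3)}$.

\noindent{\rm(ii)} Let $x\notin\Gamma$ be a Lebesgue point of $F$. Suppose that $a|f(y)-c|\le|F(y)-F(x)|$ for a.e.\ $y$, with a number $a>0$ and a constant vector $c$. Then $aG_f(x)\le C_0G_F(x)$.
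\end{lem}
\begin{proof}
(i) By the Sobolev--Poincar\'e inequality, $(f^\sharp)^{3/2}$ is bounded by a multiple of the Hardy--Littlewood maximal function of $|\nabla f|^{3/2}$. Hence $\|f^\sharp\|_{L_2}\le C_0\|\nabla f\|_{L_2}$.

By (G2), the set $B(x,s)\cap\{d\ge s/A\}$ has measure at least $s^3$. On this set $f^\sharp\ge\omega_f(B(x,s))$. Thus the Cauchy--Schwarz inequality gives
$$
\Big(\int_{d(x)}^\infty\omega_f(B(x,s))\frac{ds}s\Big)^2
\le2\int_{d(x)}^\infty\Big(\frac s{d(x)}\Big)^{1/2}\frac1{s^3}\int_{B(x,s)\cap\{d\ge s/A\}}f^\sharp(y)^2\,dy\,\frac{ds}s .
$$
In the domain of integration $d(y)/2\le s\le Ad(y)$. Moreover $\int_{B(y,s)}(s/d(x))^{1/2}dx\le C_0s^3$ by (G2). Integration in $x$ and Fubini's theorem give the bound $C_0\|f^\sharp\|_{L_2}^2$.

(ii) By \eqref{tele} we have $a\,\omega_f(B(x,s))\le C_0s^{-1}\int_0^{2s}\omega_F(B(x,t))\,dt$. A ball of radius $s$ containing $x$ lies in $B(x,2s)$, so $af^\sharp(x)\le C_0F^\sharp(x)$. Further,
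$$
a\int_{d(x)}^\infty\omega_f(B(x,s))\frac{ds}s\le C_0\int_0^\infty\frac{\omega_F(B(x,t))}{\max\{d(x),t/2\}}\,dt\le C_0G_F(x).\qedhere
$$
\end{proof}

\subsection{Remarks on the pressure law}
It is convenient to replace the density by the pressure at the ambient temperature,
$$
q=\pi(\rho,1),\qquad\bar q=\pi(\bar\rho,1),\qquad\mbox{so that}\qquad\pi=q+R\rho(\theta-1).
$$
Let $r_0:[0,\infty)\to[0,\rho_*)$ be the inverse of $\pi(\cdot,1)$. By \eqref{pc}, $\pi_c(\rho)/\rho\to\infty$ as $\rho\to\rho_*$. Hence there is $q_*>0$ such that on $[q_*,\infty)$ the function $r_0(s)s^{-1/\gamma}$ is nonincreasing and $Rr_0(s)\le s/2$. We set
$$
r(s)=r_0(\max\{s,q_*\}),\qquad h(s)=\int_0^s\frac{dt}{r(t)},\qquad p(s)=\int_0^s\frac{r_0(t)}{r(t)}\,dt .
$$
Up to a modification at moderate densities, $h(q)$ is the enthalpy of the pressure law $\pi(\cdot,1)$. The function $r$ is positive and nondecreasing, and
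\begin{equation}\label{r}
r(ts)\le t^{1/\gamma}r(s)\quad(t\ge1,\ s\ge0),\qquad\rho\le r(q),\qquad\rho\le2r(\pi(\rho,\theta)).
\end{equation}
The last inequality holds because $\pi\ge q/2$ if $q\ge q_*$, and $\rho\le r(0)$ otherwise. Since $r_0$ is differentiable at $\bar q$ and $\gamma>3$, we also have
\begin{equation}\label{r0}
r_0(s)\le C(1+s)^{1/\gamma},\qquad|r_0(s)-\bar\rho|\le C\min\{|s-\bar q|,|s-\bar q|^{1/3}\}.
\end{equation}
Finally, for all $s,t\ge0$,
\begin{equation}\label{h}
0\le s-p(s)\le q_*,\qquad s\le r(s)h(s)\le\tfrac32s,\qquad r(s)|h(s)-h(t)|\le\tfrac32|s-t| .
\end{equation}
Indeed, the middle relation follows from $r(s)(t/s)^{1/3}\le r(t)\le r(s)$ for $t\le s$. The last one is clear for $t\ge s$. For $t<s$ it follows from the concavity of $h$, which gives $h(s)-h(t)\le h(s)(s-t)/s$.

\subsection{Approximate system}
Fix $P>0$ and put $N=1+P$. Let $n$ be large, depending on $P$, and let
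$$\varepsilon=1/n,\qquad T(s)=\min\{\max\{s,0\},n\}.$$
The unknowns are a number $\sigma$ and functions $v,q,\theta$ on $\Omega_n$ such that
$$
v-(1-\chi)b\in V,\qquad q-\bar q\in H,\qquad\theta-1\in H,\qquad\mbox{where }b=\sigma\bar v .
$$
We extend them by $b,\bar q,1$ for $|x|>n$. In the approximate problem we write
\begin{gather*}
\rho=r_0(T(q)),\qquad\vartheta=T(\theta),\qquad\pi=q+R\rho(\vartheta-1),\\
j=\rho v-\varepsilon\nabla q,\qquad Q=\min\{\bS(\nabla v):\nabla v,\,n\},\\
\mathcal M(\varphi)=\int_{\Omega_n}\Big(\tfrac12\rho\,(v\cdot\nabla\varphi)\cdot(v-b)-\tfrac12\rho\,(v\cdot\nabla v)\cdot\varphi+(\pi-\bar q)\dv\varphi-\bS(\nabla v):\nabla\varphi\Big).
\end{gather*}
We require that for all $\phi\in H$ and $\varphi\in V$
\begin{gather}
\int_{\Omega_n}j\cdot\nabla\phi=\varepsilon\int_{\Omega_n}(q-\bar q)\phi,\label{a1}\\
\mathcal M(\varphi)=0,\label{a2}\\
\int_{\Omega_n}\kappa(\vartheta)\nabla\theta\cdot\nabla\phi+c_v\int_{\Omega_n}(\vartheta-1)(\varepsilon q\phi-j\cdot\nabla\phi)=\int_{\Omega_n}(Q-R\rho\vartheta\dv v)\phi,\label{a3}\\
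\sigma=\frac P{\max\{P,\bar v\cdot D\}},\qquad\mbox{where }D_i=\mathcal M(\chi e_i),\quad i=1,2,3 .\label{a4}
\end{gather}
Condition \eqref{a4} slows the stream down whenever the power would exceed $P$. It implies
\begin{equation}\label{alt}
0<\sigma\le1,\qquad b\cdot D\le P,\qquad b\cdot D=P\ \mbox{ if }\sigma<1 .
\end{equation}

Here is the plan of the proof. In Section \ref{s3} we bound the solutions of \eqref{a1}--\eqref{a4} in terms of $N$. In Section \ref{s4} we solve this system and let $n\to\infty$, using the compactness method of Lions \cite{Li}. The limit is a weak solution with velocity $\sigma\bar v$ at infinity. The real difficulty is to show that $\sigma=1$ when $P$ is large.

Roughly speaking, $E^2\lesssim b\cdot D$, while \eqref{drag} bounds $|D|$ only by $E^2$ times the density near the body. The Leray--Hopf extension gains a logarithm of $E$, whereas the density may grow like a power of $E$. We gain a power of $E$ from the Bernoulli function $\frac12|v|^2+h(q)$. It is constant along the streamlines of an inviscid barotropic flow, so energy should reach its high level sets only through viscous stresses. In Section \ref{s5} we replace it by a function $\Psi^2$ with $\nabla\Psi\in L_2$ and estimate $\int\Psi^{2\beta}|\nabla v|^2$, with $\beta>0$ independent of the data and of the pressure law. This gives $|D|\le CN^{1-c}$ for some $c>0$, and Section \ref{s6} concludes the proof.

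Level sets of the Bernoulli function are a classical tool for incompressible flows, where a maximum principle is available \cite{GW,FR,KPR}. We have no such principle. Our substitute is related to Widman's hole filling \cite{Wi} and to the test functions $|v|^\beta v$ used for evolutionary problems by Hoff \cite{Ho} and by Mellet and Vasseur \cite{MV}. The construction of $\Psi$ uses a pointwise inequality in the spirit of Haj\l asz \cite{Ha} and McShane's extension formula.

\subsection{Steady continuity equation}\label{s24}
Suppose that $\rho-\bar\rho$ and $v-b$ belong to $L_6$, that $\nabla v\in L_2(\R^3)$, and that \eqref{w1} holds. Then $\rho v\in L_\infty+L_3$, so by density \eqref{w1} holds for $\phi\in W^1_1\cap W^1_{3/2}(\R^3)$. Since $\rho\in L_{2,\loc}$ and $v\in W^1_{2,\loc}$, the theorem of DiPerna and Lions \cite{DPL} gives
\begin{equation}\label{dpl}
\dv(a(\rho)v)+(\rho a'(\rho)-a(\rho))\dv v=0\quad\mbox{in }\mathcal D'(\R^3)
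\end{equation}
for every $a\in C^1([0,\infty))$ whose derivative is constant for large arguments. By approximation it holds for $a(\rho)=\rho\log\rho$ as well.

\begin{lem}\label{ren}
Assume in addition that $q=\pi(\rho,1)\in L_\infty+L_2$. Let $w\in W^1_2(\R^3)$ be bounded and vanish outside a set of finite measure, and let $|v||\nabla w|\in L_2$. Then
$$
\int_\Omega p(q)\dv(wv)=\int_\Omega\rho h(q)\,v\cdot\nabla w .
$$
\end{lem}
\begin{proof}
Let $q_k=\min\{q,k\}$. In \eqref{dpl} take $a(0)=0$ and $a'(\rho)=h(q_k)$. Then $\rho a'-a=p(q_k)$. Since $a(\rho)v\in L_\infty+L_3$ and $w\in W^1_1\cap W^1_2$, we may test \eqref{dpl} by $w$. This gives the identity with $q_k$ in place of $q$. By \eqref{h}, $p(q_k)\le q$ and $\rho h(q_k)\le\frac32q$. As $q$ is square integrable on sets of finite measure, we may let $k\to\infty$.
\end{proof}

\section{A priori bounds}\label{s3}
In this section $(\sigma,v,q,\theta)$ solves \eqref{a1}--\eqref{a4}, and integrals are taken over $\Omega_n$.

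\subsection{Energy estimates}
\begin{lem}\label{energy}
We have $q\ge0$ and $\theta>0$ a.e., and
\begin{equation}\label{ene}
\int\Big(\bS(\nabla v):\nabla v-Q+\frac Q\vartheta+\kappa(\vartheta)|\nabla\log\vartheta|^2\Big)
+\frac\varepsilon{r_0(n)}\|q-\bar q\|_{W^1_2}^2\le b\cdot D\le P .
\end{equation}
\end{lem}
\begin{proof}
Test \eqref{a1} by $\min\{q,0\}$. Since $\rho=0$ where $q\le0$, we get $q\ge0$. Next let $0<\eta<\bar q$, put $q_\eta=\max\{q,\eta\}$ and take $\phi=\int_{\bar q}^{q_\eta}ds/r_0(T(s))$. Then $\rho\nabla\phi=\nabla q_\eta$. Integrating by parts, using $r_0(T(s))\le r_0(n)$ and letting $\eta\to0$, we find
\begin{equation}\label{e1}
\frac\varepsilon{r_0(n)}\|q-\bar q\|_{W^1_2}^2+\int(q-\bar q)\dv v\le0 .
\end{equation}
Since $v-b+\chi b\in V$, we have $\mathcal M(v-b)=-b\cdot D$. The two convective terms cancel, and
\begin{equation}\label{e2}
\int\bS(\nabla v):\nabla v=b\cdot D+\int(q-\bar q)\dv v+R\int\rho(\vartheta-1)\dv v .
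\end{equation}

Now let $\psi$ be nondecreasing, Lipschitz and piecewise $C^1$, with $\psi(1)=0$. The function $\xi(\theta)=\int_1^\theta(T(s)-1)\psi'(s)\,ds$ satisfies $0\le\xi(\theta)\le(\vartheta-1)\psi(\theta)$. Test \eqref{a3} by $\psi(\theta)$ and \eqref{a1} by $\xi(\theta)$. We obtain
\begin{equation}\label{e3}
\int\kappa(\vartheta)\psi'(\theta)|\nabla\theta|^2+I_\psi=\int(Q-R\rho\vartheta\dv v)\psi(\theta),
\end{equation}
where $I_\psi=c_v\varepsilon\int[q((\vartheta-1)\psi-\xi)+\bar q\xi]$. In particular
\begin{equation}\label{Ipsi}
0\le I_\psi\le c_v\varepsilon\int(q+\bar q)(\vartheta-1)\psi(\theta).
\end{equation}
The choice $\psi=\min\{\theta,0\}$ gives $\theta\ge0$. Next take $\psi=1-1/\vartheta_\eta$, where $\vartheta_\eta=\max\{\vartheta,\eta\}$ and $0<\eta<1$. Then
$$
\int\Big(\kappa(\vartheta)|\nabla\log\vartheta_\eta|^2+\frac Q{\vartheta_\eta}\Big)\le\int Q-R\int\rho\Big(\vartheta-\frac\vartheta{\vartheta_\eta}\Big)\dv v .
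$$
The right-hand side stays bounded as $\eta\to0$. By the Poincar\'e inequality $\vartheta>0$ a.e. We let $\eta\to0$ and add \eqref{e1} and \eqref{e2}.
\end{proof}

By \eqref{ene} and \eqref{r0},
\begin{equation}\label{small}
\varepsilon\|q-\bar q\|_{W^1_2}\le(Pr_0(n)/n)^{1/2}\to0\quad\mbox{as }n\to\infty,
\end{equation}
and we take $n$ so large that this quantity is at most $1$. From \eqref{ene}, \eqref{kappa} and the Sobolev inequality we get
\begin{equation}\label{temp}
\|\log\vartheta\|_{L_6}+\|\vartheta-1\|_{L_6}+\|\vartheta^{m/2}-1\|_{L_6}\le CN^{1/2}.
\end{equation}
Thus $\int_{\{\vartheta>2\}}\vartheta^{3m}\le CN^3$, and there is a number $\Theta$, independent of $n$, such that
\begin{equation}\label{Theta}
2\le\Theta\le CN^{1/m},\qquad\int_Z(\vartheta/\Theta)^{3m}\le1,\qquad\mbox{where }Z=\{\vartheta>\Theta\}.
\end{equation}
In particular $|Z|\le1$ and $\|\vartheta\|_{L_6(Z)}\le\Theta$. We assume $n\ge2\Theta$. Finally, $v-b=-b$ in $\mathcal B$, so the Sobolev inequality in $\R^3$ gives
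\begin{equation}\label{b}
|b|+\|v-b\|_{L_6}\le CE .
\end{equation}

\subsection{Estimates of the pressure and the velocity}
\begin{lem}\label{bounds}
Let $\delta\ge\max\{2/(\gamma-3),1/m\}$. Then $\|q-\bar q\|_{L_2+L_6}\le CN^{\gamma\delta}$, and for every measurable $U\subset\Omega_n$
\begin{equation}\label{bd}
E^2\le C(N^{1+\delta}+N^{4\delta}),\qquad\|\rho\|_{L_6(U)}+\|\vartheta\|_{L_6(U)}\le CN^\delta(1+|U|)^{1/6}.
\end{equation}
\end{lem}
\begin{proof}
Put $X=1+\|q-\bar q\|_{L_2+L_6}$ and $\Lambda=X^{1/\gamma}$. Write $q-\bar q=X(g_2+g_6)$ with $\|g_s\|_{L_s}\le1$. Then $1+q\le CX(1+|g_2|+|g_6|^3)$. By \eqref{r0} and $\gamma>3$,
\begin{equation}\label{rho}
\rho\le C\Lambda(1+f)\quad\mbox{for some $f\ge0$ with }\|f\|_{L_6}\le1 .
\end{equation}

We first estimate $E$. In \eqref{e3} take $\psi=\min\{(\theta-\Theta)_+/\Theta,1\}$, which vanishes outside $Z$. By \eqref{ene}, the first term of \eqref{e3} is at most $4\Theta P$. By \eqref{Ipsi}, \eqref{small} and \eqref{Theta}, $I_\psi\le C\Theta$. Also $\|\rho\vartheta\|_{L_2(Z)}\le C\Lambda\Theta$. Hence
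$$\int\psi Q\le C\Theta N+C\Lambda\Theta E .$$
By \eqref{ene} again, $\int(1-\psi)Q\le2\Theta P$ and $\int(\bS(\nabla v):\nabla v-Q)\le P$. We add these three bounds and use \eqref{korn} to get
\begin{equation}\label{E}
E^2\le C(\Theta N+\Lambda^2\Theta^2).
\end{equation}

Now we estimate $X$. By \eqref{b} and \eqref{rho}, $\rho|v|\le C\Lambda E(1+g)$ with $\|g\|_{L_3}\le1$. Let $\varphi$ be as in Lemma \ref{necas}. H\"older's inequality and \eqref{temp} give
\begin{align*}
\int\rho|v||\nabla v||\varphi|&\le C\Lambda E^2(\|\varphi\|_{L_2}+\|\varphi\|_{L_6}),\\
\int\rho|v||v-b||\nabla\varphi|&\le C\Lambda E^2(\|\nabla\varphi\|_{L_{6/5}}+\|\nabla\varphi\|_{L_2}),\\
\int\rho|\vartheta-1||\nabla\varphi|&\le C\Lambda N^{1/2}(\|\nabla\varphi\|_{L_{6/5}}+\|\nabla\varphi\|_{L_{3/2}}).
\end{align*}
The mean value of $q-\bar q$, viewed as a constant function on $\Omega_n$, has $L_6$ norm at most $Cn^{-1}\|q-\bar q\|_{L_2}\le C$. So \eqref{a2}, Lemma \ref{necas}, \eqref{E} and $\Theta^2\le CN$ yield
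$$
\Lambda^\gamma=X\le C(1+E+\Lambda E^2+\Lambda N^{1/2})\le C\Lambda^3N^2 .
$$
Thus $\Lambda\le CN^\delta$. As $\Theta\le CN^\delta$ too, the claims follow from \eqref{Theta}, \eqref{rho} and \eqref{E}.
\end{proof}

\section{Solution of the problem with bounded power}\label{s4}
In this section $\bar v$ and $P$ are fixed, and constants in the proofs may depend on them.

\subsection{Approximate solution}
\begin{lem}\label{exist}
For every large $n$ system \eqref{a1}--\eqref{a4} has a solution.
\end{lem}
\begin{proof}
We introduce a parameter $t\in[0,1]$. Put $b=t\sigma\bar v$ and $j=t\rho v-\varepsilon\nabla q$. Multiply by $t$ all terms of $\mathcal M$ except the viscous one, all terms of \eqref{a3} except the first one, and the fraction in \eqref{a4}. As unknowns take
$$
(\sigma,u,q-\bar q,k)\in\R\times V\times H\times H,\qquad u=v-(1-\chi)b,\quad k=\int_1^\theta\kappa(T(s))\,ds .
$$
The change of variable $\theta\mapsto k$ is $C^1$ and bi-Lipschitz.

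Given $t$ and these unknowns, we define new ones as follows. The new $q$ solves \eqref{a1} with the term $t\rho v$ given. The new $u$ solves \eqref{a2} with all terms except $\int\bS(\nabla u):\nabla\varphi$ given. The new $k$ solves \eqref{a3} with all terms except $\int\nabla k\cdot\nabla\phi$ given, where in $j$ we use the gradient of the new $q$. The new $\sigma$ is given by the modified formula \eqref{a4}. The three linear problems are solved by the Lax--Milgram lemma.

This map is continuous and vanishes for $t=0$. It is also compact. Indeed, $\rho$, $\vartheta$ and $Q$ are bounded by constants depending on $n$. On bounded sets of unknowns the functions $\rho v$, $\rho v\otimes(v-b)$ and $\pi$ are therefore precompact in $L_2$. Hence so are the gradient of the new $q$ and $(\vartheta-1)j$. The remaining given terms range in bounded subsets of finite dimensional spaces or of $L_{3/2}$, which embeds compactly in the dual of $W^1_2$.

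At a fixed point we have $0\le\sigma\le1$ and $b\cdot D\le P$. As in Lemma \ref{energy}, $q\ge0$, $t\int(q-\bar q)\dv v\le0$ and $I_\psi\ge0$. The analogue of \eqref{e2} gives $E^2\le P+C(n)E$. Then \eqref{a1} bounds $q$ in $W^1_2$, and the analogue of \eqref{e3} with $\psi=\theta-1$ bounds $\theta$ in $W^1_2$. These bounds are uniform in $t$. The Leray--Schauder theorem gives a fixed point for $t=1$.
\end{proof}

\subsection{Weak solution}
\begin{lem}\label{limit}
Let $\gamma>3$, $m\ge2$, $\bar v\in\R^3$ and $P>0$. There are $\sigma$ and a weak solution to \eqref{main} with velocity $b=\sigma\bar v$ at infinity such that \eqref{alt} holds. The solution satisfies \eqref{b} and \eqref{bd}, with $\theta$ in place of $\vartheta$, for all measurable $U\subset\Omega$. The constants in these bounds do not depend on $\bar v$ and $P$.
\end{lem}
\begin{proof}
Mark the solutions from Lemma \ref{exist} by the index $n$. By Section \ref{s3} and \eqref{r0}, $q_n$ is bounded in $L_{2,\loc}$, $\rho_n$ in $L_{2\gamma,\loc}$, and $\rho_n-\bar\rho$ in $L_6$. Along a subsequence $\sigma_n\to\sigma$, $\rho_n\rightharpoonup\rho$ in $L_{2\gamma,\loc}$, and
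$$
v_n\to v,\quad\vartheta_n\to\theta\qquad\mbox{weakly in }W^1_{2,\loc},\mbox{ strongly in }L_{s,\loc}\ (s<6),\mbox{ and a.e.}
$$
By \eqref{temp}, $\theta>0$ a.e. From \eqref{a1} and \eqref{small} we get \eqref{w1}.

\emph{Step 1: a renormalized inequality.}
Let $0\le\phi\in C_c^\infty(\R^3)$. Let $k_n$ be nondecreasing and uniformly Lipschitz functions on $[0,\infty)$, with $k_n(0)$ bounded. Put $p_n(s)=\int_0^sr_0(T(t))k_n'(t)\,dt$. Test \eqref{a1} by $\phi k_n(q_n)$ and drop the term $\varepsilon\phi k_n'|\nabla q_n|^2\ge0$. The other terms containing $\varepsilon$ tend to zero by \eqref{small}. Therefore
\begin{equation}\label{R}
\int_\Omega p_n(q_n)\dv(\phi v_n)\le\int_\Omega\rho_nk_n(q_n)\,v_n\cdot\nabla\phi+o(1).
\end{equation}

\emph{Step 2: the effective viscous flux.}
By \eqref{a1} and \eqref{a2}, in the sense of distributions in $\Omega_n$,
$$
\nabla\pi_n-\dv\bS(\nabla v_n)=-\rho_nv_n\cdot\nabla v_n-\tfrac\varepsilon2(v_n-b_n)(\Delta q_n-q_n+\bar q).
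$$
By \eqref{small}, the right-hand side is the sum of a sequence bounded in $L_{1,\loc}$ and of the divergence of a sequence tending to zero in $L_{3/2,\loc}$. Hence it is precompact in $W^{-1}_s$, $1<s<\frac32$, on balls compactly contained in $\Omega$. Its divergence equals $\Delta F_n$, where $F_n=\pi_n-\nu\dv v_n$ is bounded in $L_{2,\loc}$. By interior elliptic estimates and interpolation, $F_n$ is precompact in $L_s$ on compact subsets of $\Omega$, for every $s<2$.

Denote by $\langle\cdot\rangle$ the integral, in a variable $y$, with respect to the Young measure of $\rho_n$. Since $\pi(\rho_n,1)=T(q_n)$ is bounded in $L_{2,\loc}$, this measure is concentrated on $[0,\rho_*)$. In particular $\rho=\langle y\rangle<\rho_*$ a.e. Moreover $\pi_n-\pi(\rho_n,\theta)\to0$ in $L_{s,\loc}$ for $s<2$. Denote by $\overline{\rho\dv v}$ the weak limit of $\rho_n\dv v_n$. Since $F_n(\rho_n-\rho)\to0$ in $\mathcal D'(\Omega)$, we get
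\begin{equation}\label{evf}
\nu\big(\overline{\rho\dv v}-\rho\dv v\big)=\mathcal C:=\big\langle(\pi(y,\theta)-\pi(\rho,\theta))(y-\rho)\big\rangle\ge0 .
\end{equation}

\emph{Step 3: convergence of the density.}
In \eqref{R} take $k_n(s)=\log\max\{r_0(T(s)),\eta\}$ with small $\eta>0$. These functions are uniformly Lipschitz, because $(\log r_0)'(s)\le1/(\gamma s)$ for $s\ge q_*$. Here $p_n(q_n)=(\rho_n-\eta)_+$. Let $n\to\infty$ and then $\eta\to0$, and subtract \eqref{dpl} with $a=\rho\log\rho$. In view of \eqref{w1} and \eqref{evf},
\begin{equation}\label{osc}
\int_\Omega\mathcal C\phi\le\nu\int_\Omega z\,v\cdot\nabla\phi,\qquad z=\langle y\log y\rangle-\rho\log\rho .
\end{equation}
We have $0\le z\le1+\langle y^2\rangle$, so $z\in L_\infty+L_3$. Where $\rho>0$ we also have $z\le\langle(y-\rho)^2\rangle/\rho$.

Let $I\subset(0,\rho_*)$ be a compact neighbourhood of $\bar\rho$. The set $U$ on which $\rho\notin I$ or $|v-b|>1$ has finite measure, so $z|v|\in L_1(U)$. By \eqref{pc}, the difference quotient of $\pi_c$ has a positive lower bound on $[0,\rho_*)\times I$. Hence $z|v|\le C\mathcal C$ outside $U$. By a cut-off argument \eqref{osc} holds for $\phi=e^{-|x|/k}$, with both sides finite. Thus
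$$
\int_\Omega\mathcal C\,e^{-|x|/k}\le\frac Ck\int_\Omega\mathcal C\,e^{-|x|/k}+\frac\nu k\int_Uz|v| .
$$
Letting $k\to\infty$ we get $\mathcal C=0$. As $\pi(\cdot,\theta)$ is strictly increasing, the Young measure is a Dirac mass. For a subsequence, $\rho_n\to\rho$ and $q_n\to q=\pi(\rho,1)$ a.e.

\emph{Step 4: convergence of the velocity gradient.}
In \eqref{R} take $k_n(s)=\int_0^sdt/r(T(t))$. For $n\ge q_*$ we have $p_n=p$ and $0\le\rho_nk_n(q_n)\le\frac32q_n$. So the right-hand side of \eqref{R} tends to $\int\rho h(q)v\cdot\nabla\phi$, which equals $\int p(q)\dv(\phi v)$ by Lemma \ref{ren}. The functions $q_n-p(q_n)$ are uniformly bounded and converge a.e. Consequently
$$\limsup_{n\to\infty}\int_\Omega q_n\dv\big(\phi(v_n-v)\big)\le0 .$$
Test \eqref{a2} by $\phi(v_n-v)$. Since $2\gamma>6$, the sequences $\rho_nv_n\otimes(v_n-b_n)$ and $\rho_n(\vartheta_n-1)$ converge strongly in $L_{2,\loc}$, and $\rho_n|v_n||v_n-v|\to0$ in $L_{2,\loc}$. With \eqref{korn} we obtain $\int\phi|\nabla(v_n-v)|^2\to0$. In particular $Q_n\to\bS(\nabla v):\nabla v$ in $L_{1,\loc}$.

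\emph{Step 5: the limit equations.}
We can now pass to the limit in $\mathcal M(\varphi)$ for every $\varphi\in C_c^\infty(\R^3;\R^3)$. By \eqref{w1}, the limits of the two convective terms add up to $\int\rho v\otimes v:\nabla\varphi$. This proves \eqref{w2} and shows that $D_n$ tends to the force \eqref{drag}. Hence \eqref{a4} and \eqref{alt} hold in the limit.

The heat flux in \eqref{a3} is $\kappa(\vartheta_n)\nabla\vartheta_n+\kappa(n)\nabla(\theta_n-n)_+$. By \eqref{Theta}, the set $Z_n=\{\theta_n>n\}$ has measure at most $(\Theta/n)^{3m}$. So \eqref{e3} with $\psi=(\theta-n)_+$ and the Sobolev inequality give
$$
\kappa(n)\|\nabla(\theta_n-n)_+\|_{L_2}\le C|Z_n|^{1/3}\|Q_n-R\rho_n\vartheta_n\dv v_n\|_{L_2(Z_n)}\le Cn^{1-m}(1+r_0(n))\to0 .
$$
The other part of the flux is the product of $\kappa(\vartheta_n)^{1/2}\vartheta_n$ and $\kappa(\vartheta_n)^{1/2}\nabla\log\vartheta_n$. The first factor is at most $C(1+\vartheta_n^m)$, so it is bounded in $L_{3,\loc}$ and converges strongly in $L_{2,\loc}$. The second converges weakly in $L_2$ to $\kappa(\theta)^{1/2}\nabla\log\theta$. The terms of \eqref{a3} containing $\varepsilon$ vanish in the limit by \eqref{small}. We obtain \eqref{w3}. Finally, \eqref{class}, \eqref{w4}, \eqref{b} and \eqref{bd} follow from the bounds of Section \ref{s3} by lower semicontinuity.
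\end{proof}

\section{Bounds on the Bernoulli function}\label{s5}
In this section $(\rho,v,\theta)$ is an arbitrary weak solution with velocity $b$ at infinity. We use only \eqref{class}, \eqref{w1} and \eqref{w2}. Recall that $C_0$ depends on $A$ and $\lambda$ only; this is essential here. We put
$$G=G_v,\qquad\Xi=q_*+R\rho|\theta-1| .$$
By Lemma \ref{max}, $\|G\|_{L_2}\le C_0E$. By \eqref{h}, $|\pi-q|\le\Xi$ and $|\pi-p(q)|\le\Xi$.

\subsection{Regularization}
The pressure of a weak solution is not known to have a gradient, so the Bernoulli function cannot enter a test function directly. The next lemma provides a replacement.

\begin{lem}\label{Psi}
There is a function $\Psi\in W^1_{2,\loc}(\R^3)$ such that
\begin{gather}
|v|\le\sqrt2\,\Psi,\qquad|\nabla\Psi|\le C_0G\qquad\mbox{a.e. in }\R^3,\label{P1}\\
\rho\,\big|\tfrac12|v|^2+h(q)-\Psi^2\big|\le C_0(G+\Xi)\qquad\mbox{a.e. in }\Omega.\label{P2}
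\end{gather}
Moreover, $\Psi\le\tau_0:=|b|+1+h(\bar q+2)^{1/2}$ outside a set of finite measure.
\end{lem}
\begin{proof}
With a constant $K=K(A,\lambda)$ to be chosen in Step 2, define in $\Omega$
$$\Phi^\pm=\tfrac12|v|^2+h\big((\pi\pm KG)_+\big).$$
Call $x\in\Omega$ \emph{good} if it is a Lebesgue point of $v$ and $\pi$, and $G(x)<\infty$. Almost every point of $\Omega$ is good. Put
$$
g_t(x)=\inf_{B(x,t)}v^\sharp,\qquad\Delta(x,y)=\int_0^{|x-y|}\big(g_t(x)+g_t(y)\big)\,dt .
$$
Note that $g_t(x)$ is nonincreasing in $t$ and that $\omega_v(B(x,t))\le g_t(x)\le v^\sharp(x)$. In Steps 1--3 we show that for all good $x,y$
\begin{equation}\label{two}
\sqrt{\Phi^-(x)}\le\sqrt{\Phi^+(y)}+C_0\Delta(x,y).
\end{equation}
We may assume $x\ne y$, and we write $\Delta=\Delta(x,y)$.

\emph{Step 1: a path of balls.}
Let $z$ be the curve from (G1), from $x$ to $y$. Put $c=1/(2+4A)$ and
$$\ell(t)=c\min\{L,\ d(x)+t,\ d(y)+L-t\}.$$
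For $t\le L/2$ we have $d(x)+t\le d(z(t))+2t\le(1+2A)d(z(t))$. By this and the symmetric estimate, $\ell(t)\le d(z(t))/2$ on $[0,L]$.

Let $d_x=\min\{L,d(x)\}$ and $d_y=\min\{L,d(y)\}$. We form a family of balls $B_s$, $0<s<d_x+L+d_y$, in three stages. First, $B_s=B(x,cs)$ for $s\le d_x$. Next, $B_s=B(z(t),\ell(t))$ for $s=d_x+t$, $0\le t\le L$. Last, the ball shrinks to its centre $y$ at the rate $c$. From now on $z$ and $\ell$ denote the centre and the radius of $B_s$. They are $1$-Lipschitz functions of $s$, and $\overline{B_s}\subset\Omega$.

On the first half of the path, where $s\le d_x+L/2\le3L/2$, we have
\begin{equation}\label{half}
\ell\ge cs/3,\qquad B_s\subset B(x,2s),\qquad\mbox{hence}\qquad\omega_v(B_s)\le C_0\,\omega_v(B(x,2s)).
\end{equation}
Since $L\le A|x-y|$ and $g_t$ is nonincreasing, $\int_0^{6L}\omega_v(B(x,t))\,dt\le C_0\Delta$. By \eqref{tele}, $\fint_{B_s}|v-v(x)|^3\le C_0\Delta^3$ on the first half. The same estimates hold on the second half with $y$ in place of $x$. The two halves have one ball in common. Therefore, along the whole path,
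\begin{equation}\label{vel}
|v(x)-v(y)|\le C_0\Delta,\qquad\Big(\fint_{B_s}|v|^3\Big)^{1/3}\le|v(y)|+C_0\Delta,\qquad\int\omega_v(B_s)\,ds\le C_0\Delta .
\end{equation}

\emph{Step 2: the mean pressure along the path.}
Let $\eta$ be the cube of a nonnegative radial function from $C_c^\infty(B(0,1))$, with $\int\eta=1$. Then $\eta+|\nabla\eta|\le C_0\eta^{1/3}$. Put
$$
\eta_s(\xi)=\ell^{-3}\eta\Big(\frac{\xi-z}\ell\Big),\qquad
\varphi_s(\xi)=\Big(z'+\ell'\,\frac{\xi-z}\ell\Big)\eta_s(\xi),\qquad\Pi(s)=\int\pi\eta_s\ge0 .
$$
The function $\Pi$ is locally Lipschitz and tends to $\pi(x)$ and $\pi(y)$ at the ends of the path. We have $\partial_s\eta_s=-\dv\varphi_s$. So \eqref{w2} and \eqref{w1} give, for a.e.\ $s$,
$$
\Pi'=a_1+a_2,\qquad a_1=-\int\bS(\nabla v):\nabla\varphi_s,\qquad a_2=\int\rho\,(v\cdot\nabla\varphi_s)\cdot(v-v_{B_s}).
$$

Consider $a_2$. If $\Pi>0$, then \eqref{r} gives $\rho^3\le8r(\Pi)^3(1+\pi/\Pi)$, and so $\int\rho^3\eta_s\le16\,r(\Pi)^3$. This bound holds also if $\Pi=0$, since then $\pi\eta_s=0$. Further, $|\nabla\varphi_s|\le C_0\ell^{-3}\eta_s^{1/3}$. H\"older's inequality with exponents $3,3,3$ and \eqref{vel} give
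\begin{equation}\label{a2est}
|a_2|\le C_0\,r(\Pi)\,(|v(y)|+\Delta)\,\omega_v(B_s).
\end{equation}

Consider $a_1$. Moving the derivative from $v$ to $\varphi_s$, we get $|a_1|\le C_0\,\omega_v(B_s)/\ell$. By \eqref{half},
$$
\int_{d_x}^{d_x+L/2}|a_1|\,ds\le C_0\int_{d_x}^{3L/2}\omega_v(B(x,2s))\frac{ds}s\le C_0G(x).
$$
The last step uses the integral term of $G$ if $d_x=d(x)$, and $v^\sharp$ if $d_x=L$. The other half of the middle stage contributes at most $C_0G(y)$.

In the first and the last stage the centre is fixed. There $\varphi_s$ is a radial field, so its curl vanishes. By \eqref{korn},
$$
a_1=\nu\frac d{ds}\int\eta_s\dv v,\qquad\Big|\int\eta_s\dv v\Big|\le C_0\,\omega_v(B_s)\le C_0\big(v^\sharp(x)+v^\sharp(y)\big).
$$
It follows that $a_1$ has a primitive $\mathcal E$ on the whole path with
\begin{equation}\label{prim}
|\mathcal E(s)|\le\mathcal E_0:=\tfrac14K\big(G(x)+G(y)\big),
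\end{equation}
where $K$ depends only on $A$ and $\lambda$. This fixes $K$.

\emph{Step 3: proof of \eqref{two}.}
Let $Y=\Pi-\mathcal E+\mathcal E_0$. Then $\Pi\le Y\le\Pi+2\mathcal E_0$ and $Y'=a_2$. Since $h'=1/r$ and $r(\Pi)\le r(Y)$, it follows from \eqref{a2est} and \eqref{vel} that the total variation of $h(Y)$ is at most
$$J:=C_0(|v(y)|+\Delta)\Delta .$$
Going to the ends of the path we get $h(\pi(x))\le h(\pi(y)+2\mathcal E_0)+J$. Put $\alpha=\pi(x)$, $\alpha'=\pi(y)+KG(y)$ and $k=KG(x)$. Then $h(\alpha)\le h(\alpha'+k/2)+J$. We claim that
\begin{equation}\label{3J}
h((\alpha-k)_+)\le h(\alpha')+3J .
\end{equation}
This is obvious if $\alpha-k\le\alpha'$. Otherwise \eqref{h} and the monotonicity of $r$ give
$$
h(\alpha)-h(\alpha')\le\frac32\,\frac{\alpha-\alpha'}{r(\alpha)}\le3\,\frac{\alpha-\alpha'-k/2}{r(\alpha)}\le3\big(h(\alpha)-h(\alpha'+k/2)\big)\le3J .
$$
By \eqref{3J} and \eqref{vel}, $\Phi^-(x)\le\Phi^+(y)+C_0(|v(y)|+\Delta)\Delta$. Since $|v(y)|^2\le2\Phi^+(y)$, this implies \eqref{two}.

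\emph{Step 4: construction of $\Psi$.}
For $i\in\mathbb N$ and $x,y\in\R^3$, let $\operatorname{dist}_i(x,y)$ be the infimum of the integrals of $\min\{v^\sharp,i\}$ over polygonal lines in $\R^3$ joining $x$ and $y$. Let $X_i$ be the set of good points at which $v^\sharp\le i$. It has positive measure for large $i$.

Let $x,y\in X_i$. On a line starting at $x$, the point with arc length parameter $t$ lies in $B(x,t')$ for every $t'>t$. At this point $\min\{v^\sharp,i\}\ge g_{t'}(x)$. Hence $\int_0^{|x-y|}g_t(x)\,dt\le\operatorname{dist}_i(x,y)$, and by symmetry $\Delta(x,y)\le2\operatorname{dist}_i(x,y)$. With $C_0$ from \eqref{two} define
$$
\Psi_i(x)=\inf_{y\in X_i}\Big(\sqrt{\Phi^+(y)}+2C_0\operatorname{dist}_i(x,y)\Big),\qquad x\in\R^3 .
$$
By \eqref{two}, $\Phi^-\le\Psi_i^2\le\Phi^+$ on $X_i$. The function $\Psi_i$ is nonnegative and Lipschitz. Its increment along any segment is at most $2C_0$ times the integral of $v^\sharp$, so $|\nabla\Psi_i|\le2C_0v^\sharp$ a.e. The functions $\Psi_i$ are also uniformly bounded on a fixed set of positive measure. Thus they are bounded in $W^1_{2,\loc}(\R^3)$. A subsequence converges weakly and a.e.\ to a function $\Psi\ge0$ with $|\nabla\Psi|\le2C_0v^\sharp$ and
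\begin{equation}\label{sand}
\Phi^-\le\Psi^2\le\Phi^+\quad\mbox{a.e. in }\Omega .
\end{equation}
As $v=0$ in $\mathcal B$, this gives \eqref{P1}.

By \eqref{sand}, $\Psi^2=\frac12|v|^2+h(t)$ for some $t\ge0$ with $|t-\pi|\le KG$. Then $|t-q|\le KG+\Xi$, and \eqref{P2} follows from \eqref{h} and $\rho\le r(q)$. Finally, by \eqref{class} and $G\in L_2$, outside a set of finite measure we have $|v-b|\le1$, $\pi\le\bar q+1$ and $KG\le1$. There $\Psi\le\tau_0$.
\end{proof}

\subsection{Weighted estimates}
We need Lemma \ref{max}(i) with a weight depending on $\Psi$. No Muckenhoupt condition is known for such a weight, but \eqref{P1} is enough.

\begin{lem}\label{weight}
Let $\zeta:[0,\infty)\to[1,\infty)$ be bounded, nondecreasing, Lipschitz and piecewise $C^1$, with $s\zeta'(s)\le\zeta(s)$. Then, with $C_0$ independent of $\zeta$,
$$\|\zeta(\Psi)G\|_{L_2(\R^3)}\le C_0\|\zeta(\Psi)\nabla v\|_{L_2(\R^3)} .$$
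\end{lem}
\begin{proof}
For $0<\epsilon\le1$ consider the maps $f=(v,\epsilon\Psi)$ and $F=\tilde\zeta f$ with values in $\R^4$, where $\tilde\zeta=\zeta(|f|)$. Since $\zeta$ is nondecreasing,
\begin{multline*}
(F(y)-F(x))\cdot(f(y)-f(x))=\frac{\tilde\zeta(x)+\tilde\zeta(y)}2|f(y)-f(x)|^2\\
+\frac{\tilde\zeta(y)-\tilde\zeta(x)}2\big(|f(y)|^2-|f(x)|^2\big)\ge\frac{\tilde\zeta(x)}2|f(y)-f(x)|^2 .
\end{multline*}
Hence $\tilde\zeta(x)|v(y)-v(x)|\le2|F(y)-F(x)|$. By Lemma \ref{max}(ii), $\tilde\zeta G\le C_0G_F$ a.e. Moreover $|\nabla F|\le2\tilde\zeta|\nabla f|$. So Lemma \ref{max}(i) and \eqref{P1} give
$$
\|\tilde\zeta G\|_{L_2}\le C_0\|\tilde\zeta\nabla v\|_{L_2}+C_0\epsilon\|\tilde\zeta G\|_{L_2}.
$$
All these norms are finite, because $\zeta$ is bounded. We fix $\epsilon=\epsilon(A,\lambda)$ so small that the last term can be absorbed. Finally, $\epsilon\Psi\le|f|\le2\Psi$ and $\zeta(s)/s$ is nonincreasing, so $\epsilon\zeta(\Psi)\le\tilde\zeta\le2\zeta(\Psi)$.
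\end{proof}

We come to the key estimate of the paper.

\begin{lem}\label{key}
There is $\beta\in(0,1]$, depending only on $A$ and $\lambda$, such that for every $\tau\ge2\tau_0$ the set $U=\{\Psi>\tau\}$ satisfies $|U|\le C_0(E/\tau)^6$ and
\begin{equation}\label{hole}
\big\|\big(\tau^{-\beta}\Psi^{1+\beta}-\tau\big)_+\big\|_{L_6(\R^3)}\le C_0E\Big(1+\frac1\tau\|\Xi\|_{L_3(U\cap\Omega)}\Big).
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{Psi} the Sobolev inequality applies to $(\Psi-\tau_0)_+$. On $U$ we have $\Psi\le2(\Psi-\tau_0)$. Hence
\begin{equation}\label{U}
\tau|U|^{1/6}\le\|\Psi\|_{L_6(U)}\le C_0E .
\end{equation}
For $0<\beta\le1$ and $k>1$ put
$$\zeta=\big(\min\{\max\{\Psi/\tau,1\},k\}\big)^\beta,\qquad w=\zeta^2-1 .$$
The function $w$ is bounded and nonnegative, belongs to $W^1_2(\R^3)$ and vanishes outside $U$. By \eqref{P1},
\begin{equation}\label{gradw}
|v||\nabla w|\le C_0\,\beta\,\zeta^2G\,\mathbf 1_U .
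\end{equation}
Here and below $C_0$ does not depend on $\beta$, $k$ or $\tau$.

Thus $wv\in W^1_1\cap W^1_2(\R^3)$. It vanishes in $\mathcal B$, so it is a limit in this space of fields from $C_c^\infty(\Omega;\R^3)$. By \eqref{class}, $\rho v\otimes v+\pi\mathbf I-\bS(\nabla v)\in L_\infty+L_2$. We may therefore take $\varphi=wv$ in \eqref{w2}.

We transform the resulting terms with the continuity equation. The function $w|v|^2$ belongs to $W^1_1\cap W^1_{3/2}$ and is admissible in \eqref{w1}; see Subsection \ref{s24}. Hence
$$\int_\Omega\rho v\otimes v:\nabla(wv)=\frac12\int_\Omega\rho|v|^2\,v\cdot\nabla w .$$
Next, $\Psi^2\nabla w$ is the gradient of a bounded Lipschitz function of $\Psi$ which vanishes outside $U$. So \eqref{w1} gives $\int\rho\Psi^2v\cdot\nabla w=0$. Together with Lemma \ref{ren}, these identities yield
\begin{equation}\label{bern}
\int_\Omega\bS(\nabla v):\nabla(wv)=\int_\Omega\rho\big(\tfrac12|v|^2+h(q)-\Psi^2\big)v\cdot\nabla w+\int_\Omega(\pi-p(q))\dv(wv).
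\end{equation}
By \eqref{korn} and \eqref{gradw}, the left-hand side is at least $\int w|\nabla v|^2-C_0\beta\int\zeta^2G^2$. By \eqref{P2} and \eqref{gradw}, the right-hand side is at most $C_0\beta\int\zeta^2G^2+C_0\int_{U\cap\Omega}\zeta^2\Xi G$. Since $\int\zeta^2|\nabla v|^2=E^2+\int w|\nabla v|^2$, Lemma \ref{weight} gives
$$
\|\zeta G\|_{L_2}^2\le C_0\Big(E^2+\beta\|\zeta G\|_{L_2}^2+\|\zeta\Xi\|_{L_2(U\cap\Omega)}\|\zeta G\|_{L_2}\Big).
$$
We now fix $\beta=\min\{1,1/(2C_0)\}$, with $C_0$ from this inequality. On $U$ we have $\zeta\le\Psi/\tau$. By H\"older's inequality and \eqref{U},
$$
\|\zeta G\|_{L_2}\le C_0\big(E+\|\zeta\Xi\|_{L_2(U\cap\Omega)}\big)\le C_0E\Big(1+\frac1\tau\|\Xi\|_{L_3(U\cap\Omega)}\Big).
$$
The function $(\zeta\Psi-\tau)_+$ vanishes outside $U$, and its gradient is bounded by $2\zeta|\nabla\Psi|\le C_0\zeta G$. We apply the Sobolev inequality to it and let $k\to\infty$.
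\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s6}
{\bf Prescribed velocity.}
With $\beta$ from Lemma \ref{key} we set
$$\delta=\beta/32,\qquad m_0=1/\delta .$$
The assumptions of Theorem \ref{t1} say that $\max\{2/(\gamma-3),1/m\}\le\delta$. Let $N_0\ge2$ be a large number, independent of $\bar v$, to be chosen below. Put
$$N=\max\{N_0,|\bar v|^{1/\delta}\},\qquad P=N-1,\qquad M=N^{(1+\delta)/2}.$$
Take the weak solution from Lemma \ref{limit}. Its velocity at infinity $b=\sigma\bar v$ satisfies $|b|\le N^\delta$, and $E\le CM$ by \eqref{bd}. We have to show that $\sigma=1$.

We apply Lemma \ref{key} with $\tau=M^{3/4}$. This is allowed for $N_0$ large, since $\tau\ge N^{3/8}$ and $\tau_0\le CN^\delta$. We get $|U|\le CM^{3/2}$. By \eqref{bd},
$$
\|\Xi\|_{L_3(U\cap\Omega)}\le CN^{2\delta}(1+|U|)^{1/3}\le CN^{2\delta}M^{1/2}\le C\tau,
$$
because $N^{2\delta}\le N^{1/8}\le M^{1/4}$. So the right-hand side of \eqref{hole} is at most $CM$. On the bounded set $\Omega'=\Omega\cap\operatorname{supp}\chi$ this gives $\|\Psi^{1+\beta}\|_{L_6(\Omega')}\le CM^{1+3\beta/4}$. Therefore
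\begin{equation}\label{gain}
\|\Psi\|_{L_6(\Omega')}\le CM^{1-\frac\beta{4(1+\beta)}}\le CM^{1-\beta/8}.
\end{equation}

By \eqref{h} we have $q\le q_*+\rho h(q)$, hence $0\le\pi\le\rho h(q)+\Xi$. With \eqref{P2} we obtain
$$\rho|v|^2+\pi+|\bS(\nabla v)|\le2\rho\Psi^2+C_0(G+\Xi).$$
We insert this in \eqref{drag} and use \eqref{bd} and \eqref{gain}:
$$
|D|\le C\big(N^\delta M^{2-\beta/4}+M+N^{2\delta}\big)\le CN^{1+2\delta-\beta/8}=CN^{1-2\delta}.
$$
Consequently $b\cdot D\le CN^{1-\delta}$, with $C$ independent of $N$ and $\bar v$. For $N_0$ large this is less than $N-1=P$. By \eqref{alt} we conclude that $\sigma=1$. Thus $(\rho,v,\theta)$ is a weak solution to \eqref{main} with the prescribed velocity $\bar v$. Moreover,
$$|D|+E^2\le CN^{1+\delta}\le C(1+|\bar v|)^{m_0+1},$$
which is \eqref{poly}. Theorem \ref{t1} is proved.\hfill$\square$

\medskip
{\bf Prescribed power.}
Let $\gamma>3$, $m\ge2$ and $P>0$. Apply Lemma \ref{limit} with $\bar v=te$, $t>0$. By \eqref{b} and \eqref{bd}, $\sigma t=|b|$ is bounded by a constant which depends on $P$ but not on $t$. For large $t$ we therefore have $0<\sigma<1$, and \eqref{alt} gives $b\cdot D=P$. This proves Theorem \ref{t2}, with $b$ as the velocity at infinity.\hfill$\square$

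\end{document}
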